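\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf{E}}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pmone}{\{\pm1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Disj}{\mathrm{Disj}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
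\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}

\title{Junta Distance Approximation with Fewer than $2^{k^{1/4}}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two results, one on the tolerant testing of juntas and one on set disjointness.
\begin{enumerate}
\item The distance from $f:\pmone^n\to\pmone$ to the nearest $k$-junta can be estimated within $\pm\eps$ using $2^{O(k^{25/101}\log^4(k/\eps))}$ adaptive queries. The exponent $25/101<1/4$ improves on the $1/2$ of Iyer, Tal, and Whitmeyer and on the $1/3$ of Chen, Patel, and Servedio.
\item Under every product distribution, the disjointness matrix on $n$ elements is $\eps$-close in $L_2$ to a matrix of rank $2^{O(n^{25/101}\log^4(n/\eps))}$. This passes the exponent $1/4$, which is the limit for quantum protocols.
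\end{enumerate}
The first result follows from the second by a reduction that applies to any rank bound. The optimal query complexity remains open.
\end{abstract}

\section{Introduction}

A function $f:\pmone^n\to\pmone$ is a \emph{$k$-junta} if it depends on at most $k$ of its coordinates. Let $\calJ_{n,k}$ be the class of these functions, and let $\dist(f,\calJ_{n,k})$ be the least fraction of values of $f$ that must be changed to obtain one. Recognizing juntas from few queries is a basic problem of property testing. It models the question of whether a few features explain a given labeling.

Fischer et al.~\cite{FKRSS04} showed that juntas can be told apart from functions $\eps$-far from every junta with a number of queries independent of $n$. Blais~\cite{Bla09} reduced this number to $O(k\log k+k/\eps)$. Such testers are allowed to reject a function that is very close to a junta. This paper is about the harder task of measuring the distance.

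\subsection{Tolerant Junta Testing}

Tolerant testing was introduced by Parnas, Ron, and Rubinfeld~\cite{PRR06}.

\begin{definition}
A \emph{$(k,c_\ell,c_u)$-tolerant junta tester} has query access to $f$. With probability at least $2/3$, it accepts if $\dist(f,\calJ_{n,k})\le c_\ell$ and rejects if $\dist(f,\calJ_{n,k})\ge c_u$.
\end{definition}

An estimate of the distance within $(c_u-c_\ell)/3$ gives such a tester, so we discuss estimation with additive error $\eps$.

Blais et al.~\cite{BCELR18} gave testers for the case where $c_u/c_\ell$ is a large enough constant. De, Mossel, and Neeman~\cite{DMN19} handled every gap with $2^k\poly(k,1/\eps)$ queries. Iyer, Tal, and Whitmeyer~\cite{ITW21} obtained the first subexponential bound, $2^{\tilde O(\sqrt{k/\eps})}$. Nadimpalli and Patel~\cite{NP24} improved it to $2^{\tilde O(\sqrt{k\log(1/\eps)})}$ with a non-adaptive algorithm, which is essentially optimal among non-adaptive algorithms~\cite{CDLNS24,NP24}. The best adaptive bound we know of is $2^{k^{1/3}\polylog(k,1/\eps)}$. It is due to Chen, Patel, and Servedio~\cite{CPS26}, who also connected the problem to the agnostic learning of conjunctions.

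Adaptive lower bounds are much weaker. Chen and Patel~\cite{CP23} proved a bound of $k^{\Omega(\log(1/\eps))}$, and Tal and Yuan~\cite{TY26} extended it to further ranges of $c_\ell$ and $c_u$.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $0<\eps\le1/2$. There is an algorithm that makes
\[
2^{O(k^{25/101}\log^4(k/\eps))}
\]
adaptive queries to $f:\pmone^n\to\pmone$ and, with probability at least $2/3$, estimates $\dist(f,\calJ_{n,k})$ within $\pm\eps$. The same bound holds for estimating $\max_{|J|\le k}\sum_{S\subseteq J}\hat f(S)^2$, the largest Fourier mass on $k$ coordinates.
\end{theorem}

The second assertion improves the $2^{\tilde O(\sqrt k\log(1/\eps))}$ bound of~\cite{ITW21} for that quantity. We count only queries and make no attempt to optimize the running time.

The theorem comes from a statement about matrices. For $S,R\subseteq[n]$ let $\Disj(S,R)=\one[S\cap R=\emptyset]$. Let $W(n,\eps)$ be the least $W$ with the following property: for all distributions $\mu,\nu$ on subsets of $[n]$, some real matrix $A$ of rank at most $W$ satisfies
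\[
\E_{S\sim\mu,\,R\sim\nu}\big[(A(S,R)-\Disj(S,R))^2\big]\le\eps^2 .
\]

\begin{theorem}\label{thm:rank}
For $n\ge2$ and $0<\eps\le1/2$, we have $\log W(n,\eps)=O(n^{25/101}\log^4(n/\eps))$.
\end{theorem}

\begin{theorem}\label{thm:reduction}
For an absolute constant $C$, both quantities in Theorem~\ref{thm:main} can be estimated within $\pm\eps$, with probability at least $2/3$, using
$(k/\eps)^{O(\log(k/\eps))}\cdot W\big(2k,(\eps/k)^C\big)^{O(1)}$ queries.
\end{theorem}

Theorem~\ref{thm:main} is immediate from these two statements.

Entrywise approximation of $\Disj$ needs rank $2^{\Omega(\sqrt n)}$~\cite{KS07}, so the restriction to product distributions is essential. Their study goes back to Babai, Frankl, and Simon~\cite{BFS86}; see~\cite{HMST26} for recent work. The closest earlier result to Theorem~\ref{thm:rank} is due to Bottesch, Gavinsky, and Klauck~\cite{BGK15}. They show that, at constant error, the quantum communication complexity of disjointness under the hardest product distribution is $n^{1/4}$ up to logarithmic factors.

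Our reduction needs inverse-polynomial error, and Section~\ref{sec:protocol} gives a different proof of the exponent $1/4$ that covers this range. By the lower bound of~\cite{BGK15}, the acceptance probabilities of quantum protocols cannot give a smaller exponent. We get past it by allowing unbounded entries.

\subsection{Structure of this Paper}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} describes the ideas and their sources. Sections~\ref{sec:compress} and~\ref{sec:sieve} prove Theorem~\ref{thm:rank}. Section~\ref{sec:tester}, which can be read on its own, proves Theorem~\ref{thm:reduction}. Section~\ref{sec:open} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $[j]=\{1,\dots,j\}$. For $p\in\R^n$ and $R\subseteq[n]$, let $p(R)=\sum_{j\in R}p_j$. We use Hoeffding's bound: the mean of $O(\tau^{-2}\log(1/\delta))$ independent samples in $[-1,1]$ is within $\tau$ of its expectation, except with probability $\delta$.

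\subsection{Boolean Functions}

Write $f=\sum_S\hat f(S)\chi_S$ for the Fourier expansion of $f:\pmone^n\to\pmone$. The numbers $\hat f(S)^2$ sum to $1$. Norms of functions on $\pmone^n$ are taken under the uniform distribution. For $J\subseteq[n]$ let
\[
f_{\avg,J}(x)=\E_y[f(y)\mid y_J=x_J]=\sum_{S\subseteq J}\hat f(S)\chi_S(x).
\]
The closest junta on $J$ is the sign of $f_{\avg,J}$ (see~\cite{ITW21}). Hence
\begin{equation}\label{eq:dist}
\dist(f,\calJ_{n,k})=\tfrac12\Big(1-\max_{|J|\le k}\|f_{\avg,J}\|_1\Big).
\end{equation}

\subsection{Rank and Protocols}

Alice holds $S\sim\mu$ and Bob holds an independent $R\sim\nu$. For a matrix $A$ we write $\|A\|=(\E A(S,R)^2)^{1/2}$. Products of matrices, and functions applied to them, are always \emph{entrywise}. Rank is subadditive and submultiplicative. Thus a polynomial of degree $D\ge1$ in a matrix of rank at most $2^c$, where $c\ge1$, has rank $2^{O(cD)}$.

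Protocols use private coins, and the players know $\mu$ and $\nu$. The probability of a given partial transcript has the form $a(S)b(R)$. This has two consequences. First, the acceptance probabilities of a $c$-bit protocol form a matrix of rank at most $2^c$. Second, $S$ and $R$ remain independent after conditioning on a partial transcript. If that transcript has probability zero, we choose the conditional distributions arbitrarily.

\subsection{Polynomial Approximation}

\begin{fact}\label{fact:cheb}
For $\theta,\delta\in(0,1/2]$ there is a polynomial $Q=Q_{\theta,\delta}$ of degree $D=O(\theta^{-1/2}\log(1/\delta))$ such that:
\begin{enumerate}
\item $|Q|\le1$ on $[0,1]$, and $|Q|\le\delta$ on $[\theta,1]$;
\item $\frac12\min\{1,x/\theta\}\le1-Q(x)\le2D^2x$ for $x\in[0,1]$;
\item the coefficients of $y\mapsto Q(1-y)$ have absolute values summing to at most $15^D$.
\end{enumerate}
\end{fact}

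\begin{proof}
Take $Q(x)=\mathsf T_D\big(\frac{1+\theta-2x}{1-\theta}\big)/\mathsf T_D\big(\frac{1+\theta}{1-\theta}\big)$, where $\mathsf T_D$ is the Chebyshev polynomial. The denominator is at least $\frac12(1+\sqrt\theta)^D$, which gives item~1. Item~2 follows from $Q(0)=1$, the convexity of $Q$ on $[0,\theta]$, and the Markov brothers' inequality. For item~3, the coefficients of $\mathsf T_D$ have absolute sum at most $3^D$, and those of $\frac{2y}{1-\theta}-1$ have absolute sum at most $5$.
\end{proof}

\begin{fact}[{\cite[Theorem 4.1]{SV14}}]\label{fact:exp}
For $b>0$ and $L\ge1$, some polynomial of degree $O(\sqrt{L(b+L)})$ is within $2^{-L}$ of $e^{-x}$ on $[0,b]$.
\end{fact}

\section{Overview of Techniques}\label{sec:overview}

In this section we ignore logarithmic factors.

\subsection{Techniques for Theorem~\ref{thm:rank}}

Suppose a short protocol almost never accepts disjoint pairs and accepts every intersecting pair with probability at least $\theta$. Applying $Q_{\theta,\eps}$ to its acceptance probability gives an approximation of log-rank $\theta^{-1/2}$. Testing a random element achieves $\theta=1/n$.

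Under a product distribution we achieve $\theta=n^{-1/2}$. The players keep a nonnegative unit vector $h$, initially flat, and aim to accept with probability at least $h_i$ for each $i\in S\cap R$. A player may replace $h$ by a random vector from a public dictionary, provided this increases in expectation every coordinate in that player's set. If neither player can do so, linear programming duality gives two spread-out vectors supported on $S$ and on $R$. Such vectors are almost never orthogonal, so the players may accept. This last step is a weighted, asymmetric form of the sifting and spectral positivity arguments of Kelley and Meka~\cite{KM23} and Kelley, Lovett, and Meka~\cite{KLM24}.

To pass the exponent $1/4$, we let Alice make very small improvements for as long as she can. Bob can then either accept or make a large improvement. This saves a polynomial factor, except on a list of slightly more than $\sqrt n$ of Alice's elements.

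It remains to beat the exponent $1/2$ when Alice's set has at most $M$ elements. We use truncated inclusion--exclusion, as in Brun's sieve, but leave unexpanded every element that is strongly correlated with those already chosen. The expanded elements have Poisson-like moments, so the truncation error is small. The unexpanded elements are a small part of Alice's set, so a polynomial of lower degree handles them. The resulting log-rank is $M^{5/11}$.

\subsection{Techniques for Theorem~\ref{thm:reduction}}

Averaging $f$ outside a set $T$ multiplies $\hat f(S)$ by $\one[S\subseteq T]$. As in~\cite{CPS26}, we regard these multipliers as conjunctions under the distribution $\hat f(S)^2$. The rank bound says that a few of them approximately span all the others. Evaluating those few averages therefore suffices to evaluate all of them.

The distribution $\hat f(S)^2$ is unknown, so the spanning family has to be found. We guess a distribution and compute a family for it. The sandwiching argument of Bazzi~\cite{Baz09} and Razborov~\cite{Raz09} supplies a few measurable statistics that certify the family. If they differ from their predicted values, we improve the guess, as in Feldman's characterization of statistical query learning~\cite{Fel12}.

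\section{Reducing to Small Sets}\label{sec:compress}

In this section and the next, $n\ge2$ is the size of the universe, $0<\eps\le1/2$, and $\ell=\log(n/\eps)$.

\subsection{Moves and Dictionaries}

A \emph{state} is a vector $h\in\R^n_{\ge0}$ with $\|h\|_2=1$. A \emph{dictionary} is a finite set $\calH$ of states that contains the standard basis $e_1,\dots,e_n$. Given $h$, $\calH$, and a \emph{gain} $\lambda>1$, define for $S\subseteq[n]$ the convex set
\[
K_S=\big\{u\in\R^n_{\ge0}:\ \operatorname{supp}(u)\subseteq S,\ \ip uh=1,\ \ip ug\le\lambda\text{ for all }g\in\calH\big\}\subseteq[0,\lambda]^n .
\]
We call $S$ \emph{stuck} if $K_S\ne\emptyset$.

\begin{claim}\label{claim:move}
If $S$ is not stuck, there is a random $g\in\calH$ with $\E[g_i]\ge\lambda h_i$ for all $i\in S$.
\end{claim}

\begin{proof}
This is trivial if $h$ vanishes on $S$. Otherwise, every $u$ in the simplex with vertices $e_i/h_i$, for $i\in S$ with $h_i>0$, satisfies $\max_{g\in\calH}\ip ug>\lambda$. By the minimax theorem, some distribution on $g$ has $\E\ip ug\ge\lambda$ throughout the simplex. Now take $u$ to be a vertex.
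\end{proof}

A player who is not stuck \emph{moves} by drawing such a $g$ and announcing it as the new state. We write $\E^*$ for an expectation whose integrand is replaced by $0$ unless all the sets involved are stuck.

\begin{lemma}\label{lem:dictionary}
Fix $\mu$, $h$, $\lambda>1$, $0<\eta\le1$, and an integer $D\ge1$. There are a dictionary of size at most $n+2Dn^{1+D/2}\lambda^2/\eta^2$ and points $u_S\in K_S$, one for each stuck $S$, such that for independent $S,S'\sim\mu$,
\[
\E\nolimits^*\ip{u_S}{u_{S'}}^j\le4(\lambda+\eta)^{2j}\qquad(0\le j\le D).
\]
\end{lemma}

\begin{proof}
Put $\beta=n^{-D/2}/D$. Start with $\calH=\{e_1,\dots,e_n\}$, and at all times let $u_S$ be the point of least norm in $K_S$. As long as some state $g$ satisfies
\begin{equation}\label{eq:violate}
\Pr_{S\sim\mu}\big[S\text{ is stuck and }\ip{u_S}g>\lambda+\eta\big]>\beta,
\end{equation}
add it to $\calH$.

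Give $S$ the potential $\|u_S\|_2^2\le n\lambda^2$ if it is stuck, and $n\lambda^2+1$ otherwise. Adding $g$ shrinks each $K_S$, so no potential decreases. Consider a set $S$ in the event \eqref{eq:violate}. Either it ceases to be stuck, or its new point $u'$ satisfies $\|u'-u_S\|_2>\eta$. In the second case, convexity and the minimality of $u_S$ give $\|u'\|_2^2\ge\|u_S\|_2^2+\|u'-u_S\|_2^2$. In both cases its potential rises by at least $\eta^2$. The process therefore ends within $2n\lambda^2/(\beta\eta^2)$ steps.

Write $u=u_S$, and put $u^I=u_{i_1}\cdots u_{i_j}$ for $I=(i_1,\dots,i_j)\in[n]^j$. The moments $m_j=\E^*\ip{u_S}{u_{S'}}^j$ satisfy
\[
m_j=\sum_{I\in[n]^j}\big(\E\nolimits^*[u^I]\big)^2,\qquad m_{j+1}=\sum_{I\in[n]^j}\big\|\E\nolimits^*[u^Iu]\big\|_2^2 .
\]
The vector $\E^*[u^Iu]$ is nonnegative, so its norm equals $\E^*[u^I\ip ug]$ for some state $g$. Since \eqref{eq:violate} fails for $g$, this is at most $(\lambda+\eta)\E^*[u^I]+\beta\lambda^{j+1}\sqrt n$. By the triangle inequality, for $j<D$,
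\[
\sqrt{m_{j+1}}\le(\lambda+\eta)\sqrt{m_j}+\beta(\lambda\sqrt n)^{j+1}\le(\lambda+\eta)\sqrt{m_j}+\lambda^{j+1}/D .
\]
As $m_0\le1$, induction gives $\sqrt{m_j}\le(1+j/D)(\lambda+\eta)^j$.
\end{proof}

The next lemma says that two stuck sets almost always intersect.

\begin{lemma}\label{lem:meet}
Let $2\le\Lambda\le n$ be an integer, let $d\ge2$ be even, and put $\eta=1/(1000\Lambda^2)$. For every state $h$ and all $\mu,\nu$, there are
\begin{itemize}
\item a dictionary for Alice, with gain $1+\eta$ and size $2^{O(\Lambda^2d\log n)}$, that does not depend on $\nu$, and
\item a dictionary for Bob, with gain $\Lambda$ and size $2^{O(d\log n)}$, that does not depend on $\mu$,
\end{itemize}
such that $\Pr[S\text{ and }R\text{ are both stuck and }S\cap R=\emptyset]\le5\cdot2^{-d}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dictionary} to $\mu$ with parameters $(1+\eta,\ \eta,\ D=d/\eta)$, and to $\nu$ with parameters $(\Lambda,1,d)$. Call the resulting random vectors $u$ and $v$, and let $u',v'$ be independent copies. Define the tensors $\mathbf a_j=\E^*(u-h)^{\otimes j}$ and $\mathbf b_j=\E^*(v-h)^{\otimes j}$.

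We have $\ip{u-h}{v-h}=\ip uv-1$, which equals $-1$ when $S\cap R=\emptyset$. Since $d$ is even, the probability in question is at most
\[
\E\nolimits^*\ip{u-h}{v-h}^d=\ip{\mathbf a_d}{\mathbf b_d}\le\|\mathbf a_d\|_2\|\mathbf b_d\|_2 .
\]
Using $|x-1|\le\max\{x,1\}$ for $x\ge0$, we get
\[
\|\mathbf b_d\|_2^2=\E\nolimits^*(\ip v{v'}-1)^d\le4(\Lambda+1)^{2d}+1\le5(2\Lambda)^{2d}.
\]
On Alice's side, the binomial theorem gives
\[
\sum_{j=0}^D\binom Dj\|\mathbf a_j\|_2^2=\E\nolimits^*\big(1+\ip{u-h}{u'-h}\big)^D=\E\nolimits^*\ip u{u'}^D\le4(1+2\eta)^{2D}\le4e^{4d}.
\]
All terms on the left are nonnegative and $\binom Dd\ge\eta^{-d}$, so $\|\mathbf a_d\|_2^2\le4(e^4\eta)^d$. Finally, $4e^4\eta\Lambda^2<1/4$ yields $\|\mathbf a_d\|_2\|\mathbf b_d\|_2\le\sqrt{20}\cdot2^{-d}$.
\end{proof}

\subsection{A Protocol with Success Probability $n^{-1/2}$}\label{sec:protocol}

\begin{claim}\label{claim:process}
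Fix $i\in[n]$ and $\lambda>1$. A process starts at a state $h$ and runs for at most $r$ rounds. In each round it either stops, or replaces its current state $h'$ by a random state $g$ with $\E[g_i\mid\text{past}]\ge\lambda h'_i$. Let $Z$ be the $i$-th coordinate of the state at which it stops, with $Z=0$ if it never stops. Then $\E Z\ge h_i-\lambda^{-r}$.
\end{claim}

\begin{proof}
We use induction on $r$. The case $r=0$ holds because $h_i\le1$. If the process stops at once, then $Z=h_i$. Otherwise $\E Z\ge\lambda h_i-\lambda^{-(r-1)}=\lambda(h_i-\lambda^{-r})$. Together with $Z\ge0$, this proves the claim.
\end{proof}

\begin{lemma}\label{lem:protocol}
For all $\mu,\nu$, every state $h$, and $0<\delta\le1/2$, there is a protocol of $O(\log^3(n/\delta))$ bits whose acceptance probability $P$ satisfies:
\begin{enumerate}
\item $P(S,R)\ge h_i-\delta$ whenever $i\in S\cap R$;
\item $\E[P\cdot\Disj]\le\delta$.
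\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Lambda=2$ in Lemma~\ref{lem:meet}, so that $\eta=1/4000$. Choose $r,d=O(\log(1/\delta))$, with $d$ even, such that $(1+\eta)^{-r}\le\delta$ and $5r2^{-d}\le\delta$. Starting at $h$, the players run the following round at most $r$ times.
\begin{quote}
Take the dictionaries for the current state and for the input distributions conditioned on the transcript so far. Each player announces whether he or she is stuck. If both are, accept. Otherwise Alice moves if she can, and Bob moves if she cannot.
\end{quote}
If no round accepts, they reject. Each round costs $O(d\log n)$ bits.

For $i\in S\cap R$, every move multiplies the $i$-th coordinate by at least $1+\eta$ in expectation. So item~1 follows from Claim~\ref{claim:process} and $Z\le1$. By Lemma~\ref{lem:meet}, each round contributes at most $5\cdot2^{-d}$ to $\E[P\cdot\Disj]$, which gives item~2.
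\end{proof}

\begin{remark}
Start at the flat state $n^{-1/2}(1,\dots,1)$ with $\delta=(\eps/n)^C$ for a large constant $C$, and apply $Q_{\theta,\eps}$ to $P$ with $\theta=1/(2\sqrt n)$. This already gives $\log W(n,\eps)=O(n^{1/4}\ell^4)$. The rest of this section and Section~\ref{sec:sieve} are needed only to go below $1/4$.
\end{remark}

\subsection{Setting Aside a Short List}

\begin{theorem}\label{thm:compress}
Let $\Lambda\ge2$ be an integer with $\Lambda^9\le\sqrt n$. For all $\mu,\nu$ there are a map $S\mapsto S^*\subseteq S$ with $|S^*|\le2\Lambda^9\sqrt n$ and a matrix $B$ with entries in $[-1,1]$ such that
\[
\log\rank B=O(n^{1/4}\Lambda^{-1/2}\ell^4),\qquad\big\|\Disj(S,R)-B(S,R)\,\Disj(S^*,R)\big\|\le2\eps .
\]
\end{theorem}

\begin{proof}
Let $\delta=(\eps/n)^C$ for a large constant $C$, and let $\eta=1/(1000\Lambda^2)$. Choose $r=O(\Lambda^2\ell)$ and an even $d=O(\ell)$ such that $(1+\eta)^{-r}\le\delta$ and $5r2^{-d}\le\delta$.

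\emph{Alice's part.} Starting at the flat state, Alice plays alone for at most $r$ rounds. In each round she uses her dictionary from Lemma~\ref{lem:meet} for the current state and for $\mu$ conditioned on her messages so far. She stops if she is stuck, and moves otherwise.

Let $\tau$ range over the transcripts that end with her stopping. There are $2^{O(\Lambda^4\ell^3)}$ of them. Write $h^\tau$ for the final state and $c_\tau(S)$ for the probability of $\tau$ on input $S$. Then $\sum_\tau c_\tau(S)\le1$, and Claim~\ref{claim:process} gives
\begin{equation}\label{eq:cover}
\sum_\tau c_\tau(S)\,h^\tau_i\ge n^{-1/2}-\delta\qquad(i\in S).
\end{equation}

\emph{The continuation.} After $\tau$, Bob uses his dictionary from Lemma~\ref{lem:meet} for $\nu$ and $h^\tau$. If he is stuck, the players accept. Otherwise he moves, with gain $\Lambda$. They then run the protocol of Lemma~\ref{lem:protocol} from the new state, with the distributions conditioned on the whole transcript.

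Let $P_\tau$ be the acceptance probability of this continuation. It has log-rank $O(\ell^3)$, and
\begin{equation}\label{eq:continuation}
P_\tau(S,R)\ge\min\{1,\ \Lambda h_i^\tau-\delta\}\quad(i\in S\cap R),\qquad \E\Big[\sum_\tau c_\tau P_\tau\cdot\Disj\Big]\le2\delta .
\end{equation}
In the second bound, Lemma~\ref{lem:meet} accounts for $5\cdot2^{-d}$ in each of Alice's $r$ rounds, and Lemma~\ref{lem:protocol} accounts for $\delta$.

\emph{The list.} Call $\tau$ \emph{heavy} for $i$ if $h_i^\tau>\Lambda^{-9}$, and \emph{light} otherwise. Let
\[
S^*=\Big\{i\in S:\sum_{\tau\text{ heavy for }i}c_\tau(S)h_i^\tau\ge\tfrac12n^{-1/2}\Big\}.
\]
The coordinates of a state that exceed $\Lambda^{-9}$ sum to at most $\Lambda^9$. Hence $|S^*|\le2\Lambda^9\sqrt n$.

\emph{Amplification.} Alice's part is long and the continuation is short, so we amplify the continuation first. Let $G=\frac12(1-Q_{\Lambda^{-8},1/2})$, a polynomial of degree $O(\Lambda^4)$, and put
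\[
F(S,R)=\sum_\tau c_\tau(S)\,G\big(P_\tau(S,R)\big)\in[0,1].
\]
Then $\log\rank F=O(\Lambda^4\ell^3)$. By Fact~\ref{fact:cheb} and \eqref{eq:continuation}, $\E[F\cdot\Disj]=O(\Lambda^8\delta)$.

Suppose $i\in(S\setminus S^*)\cap R$. For each $\tau$ that is light for $i$, Fact~\ref{fact:cheb} and \eqref{eq:continuation} give $G(P_\tau)\ge\frac14\Lambda^8(\Lambda h_i^\tau-\delta)$. By \eqref{eq:cover} and the definition of $S^*$,
\[
F(S,R)\ge\tfrac14\Lambda^9\big(\tfrac12n^{-1/2}-2\delta\big)\ge\theta:=\frac{\Lambda^9}{16\sqrt n}.
\]

Set $B=Q_{\theta,\eps}(F)$. The polynomial has degree $D=O(n^{1/4}\Lambda^{-9/2}\ell)$, which gives the stated rank. There are three kinds of pairs.
\begin{itemize}
\item If $S^*$ meets $R$, the error is zero.
\item If $S$ meets $R$ but $S^*$ does not, the error is $|B|\le\eps$.
\item Disjoint pairs contribute $\E[(1-B)^2\Disj]\le4D^2\,\E[F\cdot\Disj]$ to the squared error. This is at most $\eps^2$ when $C$ is large.\qedhere
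\end{itemize}
\end{proof}

\section{A Sieve for Small Sets}\label{sec:sieve}

\begin{theorem}\label{thm:sieve}
Let $1\le M\le n$, and suppose $\mu$ is supported on sets of size at most $M$. For every $\nu$ there is a matrix $A$ with $\|A-\Disj\|\le3\eps$ and $\log\rank A=O(M^{5/11}\ell^3)$.
\end{theorem}

Write $M=t^{11}$ and $X=|S\cap R|$. Let $Q=Q_{\theta,\eps}$ with $\theta=t^{-8}/2$. Let $D=\lceil Ct^4\ell\rceil$ be an upper bound on its degree, and put $d=CD$, where $C$ is a large integer constant. If $X\ge1$ then $1-e^{-X/t^8}\ge\theta$. So Fact~\ref{fact:cheb} gives, for all $S$ and $R$,
\begin{equation}\label{eq:exponentials}
\Big|\Disj(S,R)-\sum_{s=0}^Dq_s\,e^{-sX/t^8}\Big|\le\eps,\qquad\text{where}\quad\sum_s|q_s|\le15^D .
\end{equation}
We will approximate each exponential very accurately.

We may assume $d\le M$. Otherwise the rows in the support of $\mu$ already have log-rank $O(d\log n)$. We may also assume $S\ne\emptyset$, since one row can be represented exactly at the cost of one unit of rank.

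\subsection{Phase One: Partitioning Alice's Inputs}

Alice sends a deterministic sequence of messages. Her first message is a partition of $[n]$ into at most $d$ intervals, each containing at most $2M/d$ elements of $S$. A \emph{node} $\omega$ is a nonempty sequence of messages sent by some $S$ in the support of $\mu$. We write $\mu_\omega$ for $\mu$ conditioned on reaching $\omega$. Each node carries a probability vector $p=p_\omega$ on $[n]$, which is uniform after the first message.

\begin{definition}
Fix a node $\omega$. For $U\subseteq[n]$ and $j\in[n]$, let
\[
\pi_j(U)=\Pr_{S\sim\mu_\omega}\big[j\in S\ \big|\ U\cap[j-1]\subseteq S\big],
\]
taken to be $0$ if the condition has probability zero. Let $N(U)=\{j:\pi_j(U)>8tMp_j\}$. We call $U$ \emph{admissible} if $U\cap N(U)=\emptyset$.
\end{definition}

\begin{claim}\label{claim:near}
If $|U|<d$, then $p(N(U))\le1/(2t)$. If $U$ is admissible, then $\Pr_{\mu_\omega}[U\subseteq S]\le\prod_{j\in U}8tMp_j$.
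\end{claim}

\begin{proof}
The set $U$ cuts $[n]$ into at most $d$ intervals on which $U\cap[j-1]$ is constant. Their common refinement with Alice's intervals has at most $2d$ parts. On each part the numbers $\pi_j(U)$ sum to at most $2M/d$. So $\sum_j\pi_j(U)\le4M$, which gives the first statement. The second is the chain rule.
\end{proof}

At each node, fix a list of at most $\lceil n/\eps^2\rceil$ sets $R'$ with $p(R')>t^{-5}$, having the following property: every $S$ with
\begin{equation}\label{eq:heavyR}
\Pr_{R\sim\nu}\big[p(R)>t^{-5}\text{ and }S\cap R=\emptyset\big]>\eps^2
\end{equation}
is disjoint from some set on the list. To obtain one, draw $\lceil n/\eps^2\rceil$ samples from $\nu$ and keep those with $p(R')>t^{-5}$. A fixed $S$ is missed with probability at most $e^{-n}$, so a union bound applies.

Alice now follows the first applicable rule, breaking ties in a fixed order. Rule~(a) is the idea of~\cite{BFS86}.
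\begin{enumerate}
\item[(a)] If $S$ is disjoint from a listed set $R'$, she names it. The vector $p$ is set to zero on $R'$ and renormalized.
\item[(b)] If $|S\cap N(U)|>M/t$ for some $U$ with $|U|<d$, she names $U$. The vector $p$ is doubled on $N(U)$ and renormalized.
\item[(c)] Otherwise she \emph{stops} at this node.
\end{enumerate}

\begin{claim}\label{claim:nodes}
Each $S$ visits $O(t^5\ell)$ nodes, and there are $2^{O(t^5\ell^3)}$ nodes in all.
\end{claim}

\begin{proof}
The potential $\sum_{j\in S}\ln(1/p_j)$ starts at $|S|\ln n$ and is never negative. Rule~(a) lowers it by at least $|S|/t^5$. By Claim~\ref{claim:near}, rule~(b) lowers it by at least
\[
(M/t)\ln2-|S|/(2t)\ge|S|/(6t).
\]
So there are at most $t^5\ln n$ messages of type~(a), each of $O(\ell)$ bits. There are at most $6t\ln n$ messages of type~(b). Each of these, like the first message, has $O(d\log n)=O(t^4\ell^2)$ bits.
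\end{proof}

\subsection{Phase Two: Inclusion--Exclusion}

\begin{lemma}\label{lem:sieve}
For each node $\omega$ and each $0\le s\le D$, there is a matrix $A_{\omega,s}$ of log-rank $O(t^5\ell^3)$ such that, for every $R$ with $p_\omega(R)\le t^{-5}$,
\[
\E_{S\sim\mu_\omega}\Big[\one[S\text{ stops at }\omega]\,\big(A_{\omega,s}(S,R)-e^{-sX/t^8}\big)^2\Big]\le4\cdot2^{-d}.
\]
\end{lemma}

\begin{proof}
The case $s=0$ is trivial. Otherwise put $z=s/t^8$ and $\zeta=1-e^{-z(1-1/t)}$, so that $0\le\zeta\le\min\{1,z\}$. Let $r_j=\one[j\in S\cap R]$ and $r_U=\prod_{j\in U}r_j$. These are matrices of rank one, and
\[
e^{-zX}=e^{-zX/t}\prod_{j=1}^n(1-\zeta r_j).
\]

We expand the product in the order $j=1,\dots,n$. Each term remembers a set $U\subseteq[j-1]$, initially empty. If $j\in N(U)$, the factor $1-\zeta r_j$ is left as it is. Otherwise the term splits in two, according to the summands $1$ and $-\zeta r_j$, and $j$ is added to $U$ in the second. A term is no longer expanded once $|U|=d$.

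Whether $j\in N(U)$ depends only on $U\cap[j-1]$. Hence the final terms correspond exactly to the admissible sets of size at most $d$. We obtain
\begin{equation}\label{eq:expansion}
e^{-zX}=\sum_{\substack{U\text{ admissible}\\|U|<d}}(-\zeta)^{|U|}\,r_U\,e^{-zY_U}+\Delta,\qquad Y_U=\frac Xt+\Big(1-\frac1t\Big)\sum_{j\in N(U)}r_j .
\end{equation}
All unexpanded factors lie in $[0,1]$. Therefore $|\Delta|\le z^d\,\Xi\,e^{-zX/t}$, where $\Xi$ is the number of admissible $d$-element subsets of $S\cap R$.

\emph{The remainder.} We have $\Xi\le X^d/d!\le(t/z)^de^{zX/t}$, so $\Delta^2\le(zt)^d\,\Xi$. By Claim~\ref{claim:near},
\[
\E_{S\sim\mu_\omega}[\Xi]\le\frac{(8tM\,p(R))^d}{d!}\le\frac{(8t^7)^d}{d!}.
\]
Since $zt^8=s\le D$, it follows that $\E_{\mu_\omega}[\Delta^2]\le(8D)^d/d!\le(8e/C)^d\le2^{-d}$.

\emph{The main terms.} If $S$ stops at $\omega$, then rule~(b) does not apply. So $Y_U\le2M/t$ for every $U$ in the sum, and
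\[
0\le zY_U\le2Dt^2=O(t^6\ell).
\]
Use Fact~\ref{fact:exp} to replace $e^{-x}$ on this interval by a polynomial with error $(2n+2)^{-d}$. Here $L=O(t^4\ell^2)$, so the degree is $O(t^5\ell^2)$. Let $A_{\omega,s}$ be the sum in \eqref{eq:expansion} after this replacement.

The sum has at most $(n+1)^d$ terms. So the replacement changes it by at most $2^{-d}$ when $S$ stops at $\omega$, and the error bound follows. Each $Y_U$ has rank at most $n$, which gives the rank bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Define
\[
A(S,R)=\sum_\omega\one[S\text{ stops at }\omega]\cdot\one[p_\omega(R)\le t^{-5}]\cdot\sum_{s=0}^Dq_sA_{\omega,s}(S,R).
\]
By Claim~\ref{claim:nodes} and Lemma~\ref{lem:sieve}, its log-rank is $O(t^5\ell^3)=O(M^{5/11}\ell^3)$.

When $S$ stops at $\omega$, rule~(a) does not apply, so \eqref{eq:heavyR} fails. Hence the pairs with $p_\omega(R)>t^{-5}$ contribute at most $\eps$ to $\|A-\Disj\|$. For the other pairs we use \eqref{eq:exponentials} and Lemma~\ref{lem:sieve}. The probabilities of reaching the various nodes sum to at most $H=O(t^5\ell)$, by Claim~\ref{claim:nodes}. Therefore
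\[
\|A-\Disj\|\le\eps+\eps+15^D\sqrt{4H\,2^{-d}}\le3\eps
\]
when $C$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

Since $W(n,\eps)\le2^n$, we may assume $n$ is large. Apply Theorem~\ref{thm:compress} with $\Lambda=\lceil n^{1/202}\rceil$. It gives
\[
\log\rank B=O(n^{1/4-1/404}\ell^4)=O(n^{25/101}\ell^4),\qquad|S^*|\le M=O(n^{55/101}).
\]
The set $S^*$ is a function of $S$, so it is independent of $R$. Theorem~\ref{thm:sieve}, applied to the law of $S^*$, gives a matrix $A$ of log-rank $O(M^{5/11}\ell^3)=O(n^{25/101}\ell^3)$ with $\|A(S^*,R)-\Disj(S^*,R)\|\le3\eps$. Since $|B|\le1$, the product $B(S,R)A(S^*,R)$ is within $5\eps$ of $\Disj$. Rescaling $\eps$ completes the proof.\qed

\section{From Low Rank to a Tolerant Junta Tester}\label{sec:tester}

We now prove Theorem~\ref{thm:reduction}. Here $n$ is again the number of variables of $f$. We estimate both quantities within $O(\eps)$, which suffices after rescaling $\eps$.

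\subsection{Removing the Dependence on $n$}

As in~\cite{FKRSS04,Bla09,BCELR18}, we group the coordinates at random. Put $\kappa=\eps^4/(400k^2)$ and $m=\lceil100k^2/\kappa^2\rceil$. Let $\phi:[n]\to[m]$ be uniformly random. For $T\subseteq[m]$, write $f_T=f_{\avg,\phi^{-1}(T)}$. One query to $f$ gives an unbiased $\pm1$ sample of $f_T(x)$.

\begin{lemma}\label{lem:hash}
With probability at least $0.9$, for both $p=1$ and $p=2$,
\[
\max_{|J|\le k}\|f_{\avg,J}\|_p\le\max_{|T|\le k}\|f_T\|_p\le\max_{|J|\le k}\|f_{\avg,J}\|_p+\eps .
\]
\end{lemma}

\begin{proof}
The first inequality is Jensen's inequality with $T=\phi(J)$. For the second, let $I_i=\sum_{S\ni i,\,|S|\le k}\hat f(S)^2$ and $H=\{i:I_i\ge\kappa\}$. Since $\sum_iI_i\le k$, we have $|H|\le k/\kappa$. So $\phi$ is injective on $H$ with probability at least $0.99$. Define
\[
Z_1=\sum_{|S|>k,\ |\phi(S)|\le k}\hat f(S)^2,\qquad w_b=\sum_{i\notin H,\ \phi(i)=b}I_i,\qquad Z_2=\sum_{b\in[m]}w_b^2 .
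\]
A collision among $k+1$ fixed coordinates has probability at most $k^2/m$, so $\E Z_1\le k^2/m$. Also $\E Z_2\le k\kappa+k^2/m\le2k\kappa$. By Markov's inequality, with probability at least $0.95$ we have both $Z_1\le\eps^2/2$ and $Z_2\le50k\kappa$.

Assume these events hold. Given $|T|\le k$, the set $J=H\cap\phi^{-1}(T)$ has at most $k$ elements, and
\[
\|f_T-f_{\avg,J}\|_2^2\le Z_1+\sum_{b\in T}w_b\le Z_1+\sqrt{kZ_2}\le\eps^2.\qedhere
\]
\end{proof}

Fix such a $\phi$. Let $\calD$ be the law of $\phi(S)$ when $S$ is drawn with probability $\hat f(S)^2$. On subsets of $[m]$, define $v_T(S)=\one[S\subseteq T]$. Note that $v_Tv_{T'}=v_{T\cap T'}$. By Parseval's identity, for any real coefficients $c_G$,
\begin{equation}\label{eq:parseval}
\Big\|f_T-\sum_Gc_Gf_G\Big\|_2^2=\E_{\calD}\Big(v_T-\sum_Gc_Gv_G\Big)^2,\qquad\E_{\calD}v_G=\E_x[f(x)f_G(x)].
\end{equation}
In particular, two queries give an unbiased $\pm1$ sample of $\E_\calD v_G$.

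\subsection{Spanning Families and Certificates}

Put $\gamma=\eps/(2m^{3/2})$.

\begin{lemma}\label{lem:universe}
Let $S\sim\mu$ and $T\sim\nu$ be independent subsets of $[m]$, with $|T|\le k$ always. Then the matrix $v_T(S)$ is within $\gamma/2$, in $L_2(\mu\times\nu)$, of a matrix of rank at most
$W_0=m^{O(\log(1/\gamma))}\,W(2k,\gamma/4)$.
\end{lemma}

\begin{proof}
Alice holds $S$ and Bob holds $T$. They run the following round at most $r=\lceil\log(16/\gamma^2)\rceil$ times. Let $Y$ be the set of $i$ with $\Pr[i\in T\mid\text{transcript}]>1/2$, so that $|Y|\le2k$. If $S\subseteq Y$, Alice says so and they stop. Otherwise she sends the least $i\in S\setminus Y$, and Bob says whether $i\in T$. If $i\notin T$, they stop and output $0$, which is correct.

The probability of completing all $r$ rounds without stopping is at most $2^{-r}\le\gamma^2/16$. In that case they also output $0$.

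On a transcript that ends with $S\subseteq Y$, we have $v_T(S)=\Disj(S,Y\setminus T)$. This is an instance on at most $2k$ elements under a product distribution, and we approximate it within $\gamma/4$. There are $m^{O(r)}$ transcripts, and the total squared error is at most $\gamma^2/8$.
\end{proof}

The next proof is the usual determinant argument for ridge regression.

\begin{lemma}\label{lem:span}
For every $\mu$ there is a family $\calF$ of at most $N_0=O(W_0\log(2W_0/\gamma))$ subsets of $[m]$ with the following property. For each $|T|\le k$, some $c\in\R^\calF$ with $\|c\|_2\le1$ satisfies $\|v_T-\sum_{F}c_Fv_F\|_{L_2(\mu)}\le\gamma$.
\end{lemma}

\begin{proof}
Start with $\calF=\emptyset$ and define
\[
\rho(T)=\min_{c\in\R^\calF}\Big\{\Big\|v_T-\sum_{F\in\calF}c_Fv_F\Big\|^2_{L_2(\mu)}+\gamma^2\|c\|_2^2\Big\}.
\]
While some $T$ with $|T|\le k$ has $\rho(T)>\gamma^2$, add it to $\calF$. When this ends, $\calF$ has the required property.

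Let $K$ be the Gram matrix of $\{v_F\}_{F\in\calF}$ in $L_2(\mu)$. By the Schur complement formula, adding $T$ multiplies $\det(I+K/\gamma^2)$ by $1+\rho(T)/\gamma^2>2$. So after $N$ steps this determinant exceeds $2^N$.

Now apply Lemma~\ref{lem:universe} with $\nu$ uniform on $\calF$. By the Eckart--Young theorem, the eigenvalues of $K$ other than the $W_0$ largest sum to at most $N\gamma^2/4$. Every eigenvalue is at most $N$. Hence
\[
N\ln2\le W_0\ln(1+N/\gamma^2)+N/4,
\]
which gives the bound on $N$.
\end{proof}

\begin{lemma}\label{lem:certificate}
There is $N_1=(mN_0)^{O(1)}$ such that every $\mu$ has a family $\calG(\mu)$ of at most $N_1$ subsets of $[m]$ with the following property. For each $|T|\le k$ there are linear combinations $g_T,q_T$ of $\{v_G\}_{G\in\calG(\mu)}$, each with coefficients of absolute sum at most $N_1$, such that
\[
(g_T-v_T)^2\le q_T\ \text{ on every subset of }[m],\qquad\E_\mu q_T\le\eps^2/2 .
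\]
\end{lemma}

\begin{proof}
For $0\le j<m$, let $\calF_j$ be the family of Lemma~\ref{lem:span} for the law of $S\cap[j]$. Enlarge each of its sets by $\{j+1,\dots,m\}$. Let $\calG(\mu)$ consist of all intersections of at most five sets, each of which is $[m]$, or $[m]\setminus\{i\}$ for some $i$, or a member of some $\calF_j$.

Fix $T$. For $0\le j\le m$ let $u_j(S)=\one[S\cap[j]\subseteq T]$, so that $u_m=v_T$. For $j<m$, Lemma~\ref{lem:span} gives a combination $\tilde u_j$ of $\{v_F\}_{F\in\calF_j}$ with $\|\tilde u_j-u_j\|_{L_2(\mu)}\le\gamma$ and coefficients of absolute sum at most $\sqrt{N_0}$. Let $a_i(S)=\one[i\in S]=1-v_{[m]\setminus\{i\}}(S)$. Considering the first element of $S\setminus T$, we have
\[
u_j=1-\sum_{i\in[j]\setminus T}a_iu_{i-1}.\qquad\text{Define}\qquad y_j=1-\sum_{i\in[j]\setminus T}a_i\tilde u_{i-1}.
\]
Then $\|y_j-u_j\|_{L_2(\mu)}\le m\gamma$. If $u_j(S)=1$, every $a_i$ in the sum vanishes at $S$, so $y_j(S)=1$. Consequently $y_j^2-u_j=(y_j-u_j)^2$ everywhere.

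Set $g_T=y_m$ and
\[
q_T=y_m^2-1+\sum_{i\notin T}a_iy_{i-1}^2=(y_m-u_m)^2+\sum_{i\notin T}a_i(y_{i-1}-u_{i-1})^2 .
\]
The first expression shows that $q_T$ is a combination over $\calG(\mu)$ with coefficient sum $(mN_0)^{O(1)}$. The second shows that $q_T\ge(g_T-v_T)^2$ and that $\E_\mu q_T\le(m+1)m^2\gamma^2\le\eps^2/2$.
\end{proof}

\subsection{The Algorithm}

The family $\calG(\mu)$ and the functions $g_T$ are computed from $\mu$ without queries. Put $\tau=\eps^2/(6N_1)$.

\medskip\noindent\textbf{Phase One: finding a spanning family.} Let $\mu$ be uniform on the subsets of $[m]$. Repeat the following at most $\lceil2m/\tau^2\rceil+1$ times.
\begin{enumerate}
\item For each $G\in\calG(\mu)$, compute an estimate $\alpha_G$ of $\E_\calD v_G$ within $\tau$, using \eqref{eq:parseval}.
\item If $|\alpha_G-\E_\mu v_G|\le2\tau$ for all $G$, go to Phase Two.
\item Otherwise pick a violating $G$, and let $\sigma$ be the sign of $\alpha_G-\E_\mu v_G$. Multiply $\mu(S)$ by $e^{\sigma\tau v_G(S)}$ and renormalize.
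\end{enumerate}

\noindent\textbf{Phase Two: evaluating all candidates.}
\begin{enumerate}
\item Draw $s=O(k\log(m)/\eps^2)$ uniform points $x^1,\dots,x^s\in\pmone^n$.
\item For each $G\in\calG(\mu)$ and $j\in[s]$, estimate $f_G(x^j)$ within $\eps/N_1$.
\item For each $|T|\le k$, write $g_T=\sum_Gc_Gv_G$. Let $\xi_{T,j}$ be the resulting estimate of $\sum_Gc_Gf_G(x^j)$, truncated to $[-1,1]$.
\item Output $\frac12\big(1-\max_T\frac1s\sum_j|\xi_{T,j}|\big)$ for the distance, and $\max_T\frac1s\sum_j\xi_{T,j}^2$ for the Fourier mass.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
By Hoeffding's bound, $\poly(N_1,1/\eps)$ queries make all the estimates accurate with probability at least $0.95$. Since $m=O(k^6/\eps^8)$, this is the claimed number of queries. Assume the estimates are accurate.

An update in Phase One has $\sigma(\E_\calD v_G-\E_\mu v_G)>\tau$. By Hoeffding's lemma, it changes the relative entropy $\mathrm{KL}(\calD\,\|\,\mu)$ by
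\[
-\sigma\tau\E_\calD v_G+\ln\E_\mu e^{\sigma\tau v_G}\le-\sigma\tau\Big(\E_\calD v_G-\E_\mu v_G\Big)+\tau^2/8\le-\tau^2/2 .
\]
The relative entropy starts at no more than $m\ln2$ and is never negative, so Phase Two is reached. At that point $|\E_\calD v_G-\E_\mu v_G|\le3\tau$ for all $G\in\calG(\mu)$. For every $|T|\le k$, Lemma~\ref{lem:certificate} then gives
\[
\E_\calD(g_T-v_T)^2\le\E_\calD q_T\le\eps^2/2+3\tau N_1=\eps^2 .
\]

Let $\bar f_T$ be $\sum_Gc_Gf_G$ truncated to $[-1,1]$. By \eqref{eq:parseval}, and because $|f_T|\le1$, we have $\|\bar f_T-f_T\|_2\le\eps$. Also $|\xi_{T,j}-\bar f_T(x^j)|\le\eps$.

The functions $\bar f_T$ are fixed before the points $x^j$ are drawn, and there are at most $(m+1)^k$ of them. So with probability at least $0.95$, all the empirical means of $|\bar f_T|$ and $\bar f_T^2$ are within $\eps$ of their expectations. In that case the two averages in step~4 are within $O(\eps)$ of $\|f_T\|_1$ and $\|f_T\|_2^2$, for every $T$. By Lemma~\ref{lem:hash} and \eqref{eq:dist}, both outputs are correct within $O(\eps)$. The total failure probability is at most $0.2$.
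\end{proof}

\section{Conclusions and Open Problems}\label{sec:open}

We have not determined the adaptive query complexity of junta distance approximation. The gap between Theorem~\ref{thm:main} and the lower bound $k^{\Omega(\log(1/\eps))}$ is still large. The exponent $25/101$ comes from balancing two lossy steps, and we see no reason to think it is optimal. What it shows is that the natural stopping point $1/4$ is not the answer.

The statement one would most like is $W(n,\eps)\le2^{\polylog(n/\eps)}$. By Theorem~\ref{thm:reduction}, it would give a quasi-polynomial tester and so match the form of the lower bound. We could neither prove nor refute it.

A proof would have another consequence. Suppose the $+1$ entries of an $N\times N$ Hadamard matrix, $N\ge4$, are a union of $s$ sets, each the complement of a union of $s$ rectangles. One of these sets has density at least $1/(4s)$, and its indicator is a disjointness matrix on $s$ elements. A matrix of rank $W$ and norm $O(1)$ has correlation $O(\sqrt{W/N})$ with the Hadamard matrix. Hence $N=O(s^2)\cdot W(s,1/(8s))$. A quasi-polynomial bound on $W$ would therefore place inner product outside the second level of the communication polynomial hierarchy of~\cite{BFS86}, which to our knowledge is open.

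A more modest goal is $\log W(n,\eps)\le n^{o(1)}\polylog(1/\eps)$. It would also be interesting to find, with a comparable \emph{running time}, the spanning families that our algorithm obtains by exhaustive search.

\end{document}
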